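\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{introtheorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Qs}{\mathbf Q(\sigma)}
\newcommand{\VFA}{\mathrm{VFA}}
\newcommand{\ACFA}{\mathrm{ACFA}}
\newcommand{\TV}{\widetilde{\mathrm{VFA}}}
\newcommand{\TA}{\widetilde{\mathrm{VFA}}{}^{\mathrm{an}}}
\newcommand{\Tan}{\mathrm{ACVF}^{\mathrm{an}}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\an}[1]{\langle #1\rangle}

\begin{document}
\title{Contracting Automorphisms of Analytic Valued Fields}
\author{Claude}
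\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Frobenius map $x\mapsto x^q$ acts on rigid subanalytic sets in a way that is uniform in $q$. The limit theory of algebraically closed valued fields with analytic functions and Frobenius has an explicit axiomatization and is model complete, in every characteristic. It induces no new structure on the residue field or the value group. We deduce twisted Lang--Weil estimates for all subanalytic families.

The algebraic case of the model completeness theorem is due to Dor and Hrushovski. The main new step is a control of wild ramification in fields generated by analytic functions.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and Background}
Let $K$ be a complete, algebraically closed, nontrivially valued field, with valuation ring $\OO$ and maximal ideal $\MM$. Every series in $\Z[\xi_1,\dots,\xi_m][[\rho_1,\dots,\rho_n]]$ converges on $\OO^m\times\MM^n$. The sets definable from these functions, with parameters, will be called \emph{subanalytic}. In positive characteristic they include all affinoid varieties over a local subfield of $K$, and their images under analytic maps over that subfield.

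Write $\Tan$ for the theory of these structures in equal characteristic. A \emph{Frobenius analytic field} $K_q$ is a model of $\Tan$ of characteristic $p>0$, expanded by $\sigma(x)=x^q$ for a power $q$ of $p$. Our results have the following concrete consequence.

\begin{introtheorem}[Corollary \ref{cor:LW}]\label{intro:LW}
Let $\varphi(x,y)$ be a formula in the language of valued fields with the analytic functions and $\sigma$. There are a constant $c$ and a finite set of pairs $(d,\mu)\in\mathbf N\times\Q_{\geq0}$ with the following property. For all large $q$, every $K_q$ and every parameter $b$, the set $X=\varphi(K_q,b)$ is either infinite or satisfies
\[
\bigl|\,|X|-\mu q^d\,\bigr|\leq c\,q^{d-1/2}
\]
for one of these pairs. Which case occurs is decided by formulas in $b$ that do not depend on $q$.
\end{introtheorem}

For example, $X$ may be the set of all $x$ with $(x,x^q)\in C$, where $C$ is a subanalytic correspondence. No smoothness, properness or good reduction is assumed. The theorem comes from a description of the limit theory of the structures $K_q$, and we first recall what is known about its reducts.

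\subsubsection{The Algebraic Theories}
Hrushovski \cite{H} proved that the limit theory of Frobenius on algebraically closed fields is the theory $\ACFA$ studied in \cite{CH}. Dor and Hrushovski \cite{DH} added a valuation. Their limit theory $\TV$ is the model companion of valued fields with an infinitely contracting automorphism; in characteristic zero it goes back to Durhan \cite{Du}. Dor and Halevi \cite{DHa} treated separably closed valued fields, where $\sigma$ need not be onto; see also Ramello \cite{Ra}. All of these results concern polynomial equations.

\subsubsection{Analytic Structure}
Quantifier elimination for rigid subanalytic sets is due to Lipshitz \cite{L}. The versions used here are those of Lipshitz--Robinson \cite{LR} and Cluckers--Lipshitz \cite{CL}. Analytic functions and an automorphism were studied together by Scanlon \cite{Sc} and Rideau \cite{Ri}, for fields of characteristic zero. We know of no earlier result of this kind in positive characteristic.

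\subsection{Main Results}
Let $\TA$ be the theory of models of $\TV$ with an analytic structure commuting with $\sigma$, in which every equation
\[
u^n=e\cdot F(c,c',u^\sigma,\dots,u^{\sigma^m}),\qquad n\geq 1,\quad e\in\MM,
\]
has a solution $u\in\MM$. Here $F$ is one of the series above, and $c,c'$ are tuples of parameters from $\OO$ and $\MM$.

\begin{introtheorem}[Theorem \ref{thm:mc}]
\begin{enumerate}
\item The theory $\TA$ is model complete. A completion is determined by the isomorphism type of the algebraic closure of the prime field, as a difference field.
\item The residue field and the value group are stably embedded and orthogonal. The first is a pure model of $\ACFA$ and the second is a pure ordered vector space over $\Qs$.
\end{enumerate}
\end{introtheorem}

\begin{introtheorem}[Theorem \ref{thm:frob}]
A sentence follows from $\TA$ if and only if, for all but finitely many prime powers $q$, it holds in every $K_q$.
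\end{introtheorem}

\subsubsection{The Method}
To extend an embedding from a difference field $E$ to its algebraic closure, one must control the Artin--Schreier classes of $E$ that are fixed by a power of $\sigma$. In \cite{DH} this is done through the ramification theory of Abhyankar function fields. Once we close under analytic functions, even one new element generates an extension of infinite transcendence degree, and that theory no longer applies.

We use definability instead. A periodic class has representatives whose poles run through infinitely many Archimedean classes. On the other hand, the best pole obtainable from a fixed power series is definable over a small model, whose value group has finite rank. Comparing the two shows that the class is trivial, or else that it has a representative whose Taylor series may be truncated. The truncated class is algebraic and can be analysed directly.

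Several ingredients are borrowed. The division into residual, Henselian and wild steps follows \cite{DH}. The additive approximation in Section \ref{ss:wild} is modelled on Kaplansky \cite{Ka}, and the normal form in Lemma \ref{lem:poly} on Kuhlmann \cite{Ku2}. The counting argument uses Hrushovski's idea of scattered sets \cite{H}; an algebraic version of the estimate is stated in the introduction of \cite{DH}.

\subsubsection{Scope}
We treat algebraically closed fields only, so the imperfect fields of \cite{DHa} are not covered. Our embedding theorem assumes that the value group of the base is a $\Qs$-vector space. This suffices for all the statements above, but we do not claim the full quantifier elimination of \cite{DH}.

\section{Preliminaries}

\subsection{Conventions and Notation}
Valued fields have equal characteristic, with characteristic exponent $p$. The valuation $v$ is written additively. The residue field and value group of $A$ are $k_A$ and $\Gamma_A$, and $A^\perf$ is its perfect hull. We write $\gamma\ll\delta$ if $n\gamma<\delta$ for all $n\in\mathbf N$. For an element $z$ of a difference field we put $z_j=\sigma^j(z)$.

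A model of $\VFA$ is a perfect valued field with an automorphism $\sigma$ such that $\gamma\ll\sigma\gamma$ for all $\gamma>0$. The field $\Qs$ is ordered by $\sigma>\Q$.

\begin{fact}[\cite{DH}; see also the summary in \cite{DHa}]\label{fact:DH}
\begin{enumerate}
\item $\TV$ is the asymptotic theory of Frobenius on algebraically closed, nontrivially valued fields. In a model $K$, the residue field is a model of $\ACFA$, the value group is a nonzero $\Qs$-vector space, and $K^\times$ is a divisible $\Z[\sigma]$-module. Nonzero additive difference operators are onto. Simple residual roots of difference polynomials over $\OO$ lift, for $\sigma$ and for each twist $\sigma/p^a$.
\item The theory $\TV$ is complete over any algebraically closed model of $\VFA$.
\item Let $E\models\VFA$ be Henselian. If no nontrivial difference field extension of $E$ is finite and Galois, then $E$ has a unique algebraic closure as a model of $\VFA$, up to isomorphism over $E$.
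\end{enumerate}
\end{fact}

\subsection{Analytic Structure}
An \emph{analytic structure} assigns to each $F\in\Z[\xi_1,\dots,\xi_m][[\rho_1,\dots,\rho_n]]$ a function $\OO^m\times\MM^n\to\OO$. The assignment respects coordinates, ring operations and substitution. The language of $\Tan$ has the valuation, division, and these functions extended by zero. Its models are the algebraically closed, nontrivially valued fields with analytic structure.

A subfield is \emph{analytic} if it is closed under all the functions. We write $A\an x$ for the analytic subfield generated by $A$ and $x$.

\begin{fact}[\cite{LR}, {\cite[Section 4.5]{CL}}]\label{fact:CL}
\begin{enumerate}
\item $\Tan$ eliminates quantifiers.
\item A field with analytic structure is Henselian, and the structure extends uniquely to every algebraic extension. Thus an algebraic extension of an analytic subfield is analytic.
\end{enumerate}
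\end{fact}

\section{Analytic Hulls}\label{s:hulls}

In this section we describe $A\an x$ for three kinds of tuples $x$. The arguments are standard uses of Weierstrass preparation and Noetherianity, as in \cite{CL}. We include them because we need their precise form.

Here and in Section \ref{s:AS} we work in a saturated model of $\Tan$, and \emph{definable} refers to that theory. The letter $A$ denotes a small, algebraically closed analytic subfield. If it is nontrivially valued, then it is an elementary submodel.

\subsection{Functions on a Polydisc}
An \emph{$A$-polydisc} is a set $B=\{x: v(x_i-a_i)>r_i\}$ with $a_i\in A$ and $r_i=v\lambda_i\in\Gamma_A$. A function on $B$ is \emph{analytic over $A$} if it has the form
\[
f(x)=e\cdot F\bigl(c,c',(x-a)/\lambda\bigr),
\]
with $e\in A$ and tuples $c,c'$ from $\OO_A,\MM_A$. These functions form a ring. It is independent of the centre, and it is stable under the Hasse derivatives $D_\alpha$. Restrictions to smaller $A$-polydiscs are again analytic.

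\begin{lem}\label{lem:disc}
Let $f$ be analytic on $B$.
\begin{enumerate}
\item The minimum $v_B(f)=\min_\alpha\bigl(vD_\alpha f(a)+\alpha\cdot r\bigr)$ exists and is independent of the centre. It is $\infty$ only if $f=0$, and $f$ has a presentation with $ve=v_B(f)$.
\item Let $P$ be the Taylor polynomial of degree $<N$ at $a$. If $B'$ has centre $a$ and radii $r_i+s$ with $s\geq0$, then $v_{B'}(f-P)\geq v_B(f)+Ns$.
\item A nonzero $f$ is zero-free if and only if $vf(a)=v_B(f)$. In that case $f(x)/f(a)\in1+\MM$ on $B$, and $1/f$ is analytic.
\item $v_B(f)=\inf_{x\in B}vf(x)$.
\item In one variable, a nonzero $f$ has finitely many zeros, all in $A$. If the linear term is the first to attain $v_B(f)$, there is exactly one zero, and it lies in the analytic field generated by the parameters.
\end{enumerate}
\end{lem}

\begin{proof}
Write $F=\sum F_\alpha\rho^\alpha$ over the Noetherian ring of series in the parameter variables. Finitely many $F_\alpha$ generate the ideal of all coefficients, so $F=\sum_{\alpha\in J}F_\alpha G_\alpha$ with $J$ finite. If all the $F_\alpha(c,c')$ with $\alpha\in J$ vanish, then $f=0$. Otherwise factor out one of least value, and treat the quotients as new parameters. This gives the presentation in (1). Changing the centre in it cannot decrease the minimum, so by symmetry the minimum is unchanged. Part (2) follows from the definition.

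For (3), normalize so that $B=\MM^n$, $a=0$ and $v_B(f)=0$. If $f(0)$ is a unit, expand $1/f$ as a geometric series. Otherwise let $d\geq1$ be the least degree of a unit coefficient. Restricting to a line with residually generic direction gives a unit multiple of
\[
\sum_{i<d}\eta_i\tau^i+\tau^d(1+\tau G),\qquad \eta_i\in\MM_A .
\]
Regard the $\eta_i$ as variables. Weierstrass preparation writes this series as a unit times a monic polynomial of degree $d$ with lower coefficients in $(\eta)$. So $f$ has a zero. The same factorization proves (5).

Finally, suppose $vf\geq\gamma>v_B(f)$ on $B$. Subtracting a constant of intermediate value gives a zero-free function contradicting (3). This proves (4).
\end{proof}

\subsection{Chains of Polydiscs}
\begin{defn}
A chain of $A$-polydiscs is \emph{transcendental} if every nonzero function analytic over $A$ on a member is zero-free on some smaller member.
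\end{defn}

\begin{lem}\label{lem:chain}
A chain is transcendental if and only if every $A$-definable set contains, or is disjoint from, one of its members. In that case all tuples $w$ in the intersection have the same type over $A$, and $A\an w$ is an immediate extension of $A$. Each element of $A\an w$ equals $f(w)$ for some $f$ analytic on a member, and $vf(w)=v_B(f)$ for all small members $B$.
\end{lem}

\begin{proof}
Suppose that the chain is transcendental. We show by induction that every term over $A$ is, on some member, either zero or analytic and zero-free. Sums and products are clear, and inverses are given by Lemma \ref{lem:disc}(3). A zero-free function has constant value $v_B(f)$, and has a presentation with $ve=v_B(f)$. So it can be substituted into any series whose domain contains its values. Quantifier elimination now gives all the assertions.

Conversely, the zero set of a nonzero analytic function contains no polydisc, by Lemma \ref{lem:disc}(1).
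\end{proof}

By Lemma \ref{lem:disc}(5), a chain of discs in one variable is transcendental whenever no point of $A$ lies in all of them.

\subsection{Gauss Tuples}
A tuple $w$ from $\OO$ is a \emph{Gauss tuple} over $A$ if its residues are algebraically independent over $k_A$.

\begin{lem}\label{lem:gauss}
All Gauss tuples of a given length have the same type over $A$. Every nonzero element of $A\an w$ has the form
\[
e\cdot F\bigl(c,w,1/P(w),c'\bigr),
\]
where $e\in A$, the tuples $c,c'$ are from $\OO_A,\MM_A$, the polynomial $P\in\OO_A[x]$ has nonzero reduction, and the value of $F$ is a unit. In particular $A\an w$ is immediate over $A(w)$.
\end{lem}

\begin{proof}
Without the last condition, such expressions form a ring. We first normalize them. Discard the terms of $P$ with coefficients in $\MM$, and compensate by a geometric series. Thus we may assume that $P$ is monic for the lexicographic order.

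Let $R$ be the ring of series in the parameter variables, which include the other coefficients of $P$. Modulo $Py-1$ we have $F=\sum F_im_i$. Here the $m_i$ are the monomials in $x,y$ not divisible by the leading monomial of $Py$, and the $F_i\in R$ tend to zero $\rho$-adically. By Noetherianity and the Artin--Rees lemma, $F=\sum_{i\in J}F_iG_i$ with $J$ finite.

Either the expression is zero, or we can factor out an $F_i(c,c')$ of least value. The residue of the remaining factor is then a nontrivial linear combination of the $m_i(\bar w,1/\bar P(\bar w))$. These are linearly independent over $k_A$, so that factor is a unit.

Such a unit has the form $Q(w)P(w)^{-n}+\sum c'_iH_i$ with $\bar Q\neq0$. It can therefore be inverted by a geometric series. Normalized expressions can also be substituted into series. None of this depends on the choice of $w$, so we conclude by quantifier elimination.
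\end{proof}

By compactness, each formula of the Gauss type follows from a condition $x\in\OO^n\wedge vQ(x)=0$ with $\bar Q\neq0$. Hence the Gauss type over any larger base is finitely satisfiable in $A$. By compactness again, $\deg Q$ is bounded when the formula varies in a family. Hence the Gauss type is definable without parameters.

\subsection{Tuples with Independent Values}
By a \emph{monomial} we mean an expression $dx^k$ with $d\in A^\times$ and $k\in\Z^n$.

\begin{lem}\label{lem:mono}
Let $z$ be a tuple whose values are $\Q$-linearly independent over $\Gamma_A$. Then $A\an z$ is immediate over $A(z)$. Every formula over $A$ true of $z$ follows from finitely many inequalities $v(dx^k)>0$ true of $z$.
\end{lem}

\begin{proof}
Consider expressions $dx^kF(c,\mu_1,\dots,\mu_s)$, where $c$ is from $\OO_A$ and the $\mu_i$ are monomials of positive value at $z$. They form a ring. We claim that each is zero, or can be rewritten with $F\in1+(\rho)$, on a set defined by finitely many inequalities true of $z$.

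Grade the series by giving $\rho_i$ the exponent of $\mu_i$. Finitely many homogeneous components $F_k$, with $k\in J$, generate the ideal of all of them. A series that is homogeneous of nonzero degree lies in $(\rho)$. So Artin--Rees gives
\[
F=\sum_{k\in J}F_k(1+G_k),\qquad G_k\in(\rho).
\]
The monomials in $\rho$ of degree zero form a finitely generated monoid, and those of degree $k$ are finitely generated over it. The generators of degree zero evaluate to constants in $\MM_A$. Hence $F_k(c,\mu)=d_kx^k$ with $d_k\in A$. The nonzero $d_kz^k$ have distinct values, and factoring out the one of least value proves the claim.

Normalized expressions can be inverted and substituted into series. Now apply quantifier elimination.
\end{proof}

\begin{cor}\label{cor:gamma}
\begin{enumerate}
\item The value group of a finitely generated analytic field has finite rational rank.
\item Let $X\subseteq\Gamma^{n+1}$ be definable over a model $N$. Each fibre $X_\gamma\subseteq\Gamma$ is a finite union of points and intervals. Its finite endpoints lie in $\Gamma_N+\sum\Q\gamma_i$.
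\item An $N$-definable function $\Gamma^n\to\Gamma$ agrees at each point with one of finitely many affine functions, with rational slopes and constant term in $\Gamma_N$.
\end{enumerate}
\end{cor}

\begin{proof}
After an affine change of variable, an element outside $A$ falls under one of Lemmas \ref{lem:chain}, \ref{lem:gauss} and \ref{lem:mono}. So adjoining it raises the rank by at most one. This gives (1).

By Lemma \ref{lem:mono}, the fibre $X_\gamma$ is definable over a model with value group $\Gamma_N+\sum\Q\gamma_i$. By the same lemma, the type of a new value over a model is determined by its cut. Compactness gives (2), and then (3).
\end{proof}

\section{Artin--Schreier Classes}\label{s:AS}

The aim of this section is to limit how far the pole of an Artin--Schreier class can be reduced in an analytic hull. We assume $p>1$ and put $\wp(y)=y^p-y$. In a field $E$ we write $a\equiv a'$ if $a-a'\in\wp(E)$. If $E$ is Henselian, then $\MM_E\subseteq\wp(E)$.

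\subsection{Evasive Classes}
\begin{defn}
An element $\epsilon\geq0$ of $\Gamma_E$ is a \emph{bound} for $a\in E$ if $a\equiv a'$ for some $a'$ with $va'\geq-\epsilon$. We call $a$ \emph{evasive} if $0$ is not a bound, and for every bound $\epsilon$ there is a bound $\epsilon'\ll\epsilon$.
\end{defn}

Since $a\equiv a^p$, every bound in $E^\perf$ has a multiple which is a bound in $E$. So evasiveness is the same in $E$ and in $E^\perf$.

For evasive $a$, let $H(a)$ be the set of $\gamma$ such that $|\gamma|$ is smaller than every bound. This is a convex subgroup. A subgroup $G\subseteq\Gamma_E$ of finite rational rank has finitely many Archimedean classes. Therefore
\begin{equation}\label{eq:gap}
\text{there is a bound }\epsilon\text{ with }\epsilon\ll|g|\text{ for all }g\in G\setminus H(a).
\end{equation}

\begin{lem}\label{lem:trace}
Let $E'/E$ be a finite Galois extension of Henselian fields, and let $\theta\in E'$ have trace $1$. Suppose that $v\theta\geq-\delta$, where $0\leq\delta\in\Gamma_E$. If $\epsilon\in\Gamma_E$ bounds $a\in E$ in $E'$, then $\epsilon+p\delta$ bounds $a$ in $E$.
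\end{lem}

\begin{proof}
Suppose $v(a-\wp y)\geq-\epsilon$. Then $v(\tau y-y)\geq-\epsilon/p$ for every automorphism $\tau$. Put $y_0=\operatorname{Tr}(\theta y)$. The difference $y_0-y=\sum_\tau\tau(\theta)(\tau y-y)$ has value at least $-\epsilon/p-\delta$.
\end{proof}

\subsection{The Gauss Case}
\begin{prop}\label{prop:gauss}
Let $w$ be a finite Gauss tuple over $A$. A finite unramified extension $E$ of $A\an w$ has no evasive element.
\end{prop}

\begin{proof}
Write $E=A\an w(\theta)$, where $\theta$ is a root of a monic polynomial over $\OO_{A(w)}$ with separable irreducible reduction. The value of an element of $E$ is the least value of its coordinates in the basis $(\theta^i)$.

Suppose that $a$ is evasive. Let $N\subseteq A$ be a model over which the polynomial of $\theta$ and the coordinates of $a$ are defined, as terms in $w$. By Corollary \ref{cor:gamma}(1) we can take $G=\Gamma_N$ of finite rank. Choose $\epsilon$ by \eqref{eq:gap}. Choose $y=\sum t_i(e,w)\theta^i$, with terms $t_i$ and a tuple $e$ from $A$, such that $v(a-\wp y)\geq-\epsilon$.

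Keep the terms fixed and let $e$ vary. Let $W$ be the set of $\delta$ such that, for some $e$, all coordinates of $a-\wp y$ have value at least $-\delta$ on the Gauss type. This is an $N$-definable final segment containing $\epsilon$. Its endpoint lies in $G\cup\{-\infty\}$, so it is negative or belongs to $H(a)$. Since $A$ is a model, every nonnegative element of $W\cap\Gamma_A$ is a bound. No bound lies in $H(a)$, so $H(a)=0$.

Take $t\in A$ of value $\epsilon$ and put $N'=N\an t^\alg$. Its value group is $G\oplus\Q\epsilon$, and $\epsilon$ lies in the smallest Archimedean class of that group. Since $N'$ is a model, we can choose $e$ in $N'$. The coordinates of $a-\wp y$ then lie in $N'\an w$ and have value at least $-\epsilon$.

Present these coordinates as in Lemma \ref{lem:gauss}. Each parameter $c'_i$ has a power of value greater than $\epsilon$. So truncating the series at a high degree changes the coordinates only by elements of $\MM$. Thus we may assume that $a\in A(w,\theta)$.

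By the generalized stability theorem \cite{Ku1}, the Henselization $F$ of $A(w,\theta)$ is defectless. Let $\wp(x)=a$. Since the value group is divisible, $F(x)/F$ has residue degree $p$. Since $E/F$ is immediate, so has $E(x)/E$. Hence $x$ has a best approximation in $E$. This gives a least bound for $a$, a contradiction.
\end{proof}

\subsection{The Case of a Chain}\label{ss:cuts}
Let $\Delta\subseteq\Gamma_A$ be a convex subgroup. We consider two kinds of cuts $C$:
\begin{itemize}
\item $\Delta^+$, the initial segment generated by $\Delta$, where $\Delta\neq0$;
\item $\Delta^-=\{r: r<\Delta\}$, where $\Delta\neq\Gamma_A$.
\end{itemize}
Given a tuple $w$, put $B_r=\{x: v(x_i-w_i)>r\text{ for all }i\}$. We call $w$ a \emph{$C$-chart} if the $B_r$ with $r\in C$ are $A$-polydiscs and form a transcendental chain.

Let $w$ be a $C$-chart. If $v_{B_r}(f)\geq-\epsilon$ with $\epsilon\in\Delta$, then $f$ is constant modulo $\MM$ on $B_{r+\epsilon}$, and $r+\epsilon\in C$. Since $A=\wp(A)$, we obtain:
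\begin{equation}\label{eq:small}
\text{an element of }A\an w^\perf\text{ with a bound in }\Delta\text{ has trivial class.}
\end{equation}

\begin{lem}\label{lem:poly}
Let $w$ be a $\Delta^-$-chart and let $a\in A[x]$. Suppose that every $\epsilon>\Delta$ bounds $a(w)$ in $A\an w$. Then $a(w)\equiv\ell(w)$ in the Henselization of $A(w)$, for a linear form $\ell$ none of whose coefficients has value in $\Delta^-$.
\end{lem}

\begin{proof}
For a multi-index $\alpha$ not divisible by $p$, put
\[
\tilde a_\alpha=\sum_{n\geq0}(D_{p^n\alpha}a)^{1/p^n}\in A[x^{1/p^\infty}].
\]
This depends only on the class of $a$ modulo $\wp(A[x])$. For any centre $c$ from $A$, that class contains
\[
a_c=\sum_\alpha\tilde a_\alpha(c)(x-c)^\alpha .
\]

Let $e_i$ denote the unit multi-indices. Choose $s\in\Delta^-$ such that each $\tilde a_{e_i}$ is zero or zero-free on $B_s$. Then $\mu=\min_iv\tilde a_{e_i}(c)$ is independent of $c\in B_s$. Computing $\tilde a_{e_i}$ from $a_c$, we find that its coefficient at $(x-c)^{\alpha-e_i}$ is $\alpha_i\tilde a_\alpha(c)$. Apply Lemma \ref{lem:disc}(3) to a high $p$-power of $\tilde a_{e_i}$, with $p\nmid\alpha_i$. This gives
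\[
v\tilde a_\alpha(c)\geq\mu+(|\alpha|-1)|s|.
\]
Suppose that $\mu\notin\Delta^-$, and take $c\in B_{s/4}$. The nonlinear part of $a_c(w)$ then has value at least $\mu+|s|/2>0$, and we are done.

Suppose instead that $\mu<\Delta$. By hypothesis there are $r\geq s$ in $\Delta^-$ and functions $y,a'$, analytic on $B_r$, with $a=a'+\wp y$ and $v_{B_r}(a')>\mu$. Take $c\in B_r$. After adding a polynomial to $y$, we have $a_c=a'+\wp y$.

Now $v_{B_r}(a_c)\geq\mu+r$, so $v_{B_r}(y)\geq(\mu+r)/p$. Hence all first derivatives of $y$ and $a'$ at $c$ have value greater than $\mu$. This contradicts
\[
\tilde a_{e_i}(c)=\partial_ia'(c)-\partial_iy(c).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:chain}
Let $w$ be a $C$-chart and let $a\in A\an w$ be evasive. Then $C=\Delta^-$, and $a\equiv\ell(w)$ for a linear form $\ell$ as in Lemma \ref{lem:poly}.
\end{prop}

\begin{proof}
Regard $a$ as a function analytic on some $B_{r_0}$. Let $N\subseteq A\an w^\alg$ be a model containing $w$ and the parameters of $a$, such that $G=\Gamma_N\subseteq\Gamma_A$ has finite rank. Put $H=H(a)$, and choose $\epsilon$ by \eqref{eq:gap}. There are $r\in C$ and a function $y$, analytic on $B_r$, such that $v(a-\wp y)\geq-\epsilon$ on $B_r$. Let $F$ be the series presenting $y$.

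Let $W$ be the set of pairs $(s,\delta)$, with $s\geq r_0$, satisfying the following condition. For some choice of parameters, $F$ presents a function $y$ on a polydisc containing $B_s$, and $v(a-\wp y)\geq-\delta$ on $B_s$.

The set $W$ is $N$-definable, is upward closed in both coordinates, and contains $(r,\epsilon)$. If $(s,\delta)\in W$ with $s\in C$ and $\delta\in\Gamma_A$, then the parameters can be found in $A$, because $B_s$ is $A$-definable.

\textbf{Step 1.} We show that $C=\Delta^-$ and $H=\Delta$. By \eqref{eq:small} we have $H\supseteq\Delta$. If the claim fails, then $H\neq0$, and after increasing $r$ we may assume that $r\in H$.

The endpoint of the fibre $W_r$ is $-\infty$ or has the form $g+\lambda r\leq\epsilon$, with $g\in G$ and $\lambda\in\Q$. By the choice of $\epsilon$, either $g<0$ or $g\in H$. So $W_r$ contains a positive element of $H$. That element is a bound for $a$, which is impossible.

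\textbf{Step 2.} We show that $a$ is equivalent to a polynomial. The final segment $\{s:(s,\epsilon)\in W\}$ has an endpoint
\[
g+\lambda\epsilon\leq r<\Delta,\qquad g\in G,\ \lambda\in\Q .
\]
Either $\epsilon\ll|g|$, or $g\in\Delta$ and $\lambda<0$. In both cases $(s,\epsilon)\in W$ for $s=-\epsilon/n$ with $n$ large.

So $a\equiv a'(w)$, where $a'$ is analytic over $A$ on $B_s$ and $v_{B_s}(a')\geq-\epsilon$. Take a Taylor polynomial of $a'$ of degree greater than $2n$, centred at a point of $B_{s/2}$ in $A$. By Lemma \ref{lem:disc}(2), it agrees with $a'$ at $w$ modulo $\MM$. Lemma \ref{lem:poly} now applies.
\end{proof}

\section{Extending Embeddings}

In this section we prove the embedding theorem for $\TA$. Embeddings are understood to respect the valuation, the analytic functions and $\sigma$, unless we say otherwise.

\begin{defn}
A \emph{base} in a model of $\TA$ is an algebraically closed analytic subfield $A$ such that $\sigma A=A$ and $\Gamma_A$ is a $\Qs$-vector space, possibly zero.
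\end{defn}

\begin{thm}\label{thm:embed}
Let $K$ and $K'$ be models of $\TA$, with $K'$ being $|K|^+$-saturated. Let $f\colon A\to K'$ be an embedding of a base $A\subseteq K$. Let $f_k\colon k_K\to k_{K'}$ and $f_\Gamma\colon\Gamma_K\to\Gamma_{K'}$ be embeddings, of difference fields and of ordered $\Qs$-vector spaces, extending the maps induced by $f$. Then $f$ extends to an embedding of $K$ inducing $f_k$ and $f_\Gamma$.
\end{thm}

We fix these data for the rest of the section. All extensions of $f$ are required to be compatible with $f_k$ and $f_\Gamma$. A class in $E/\wp(E)$ is \emph{periodic} if it is fixed by a power of $\sigma$. In characteristic zero, all statements about such classes are to be ignored.

\begin{lem}\label{lem:criterion}
Suppose that $f$ extends to a perfect analytic subfield $E=\sigma E$ of $K$. Assume that $k_E$ is algebraically closed and that $\Gamma_E$ is a $\Qs$-vector space.
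\begin{enumerate}
\item Every nonzero periodic class of $E$ is evasive.
\item If there is no such class, then $f$ extends to the base $E^\alg$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\OO_E\subseteq\wp(E)$, and the bounds of a periodic class are stable under some $\sigma^{-n}$. This gives (1).

The field $E$ is Henselian, with algebraically closed residue field and divisible value group. So its absolute Galois group is a pro-$p$ group. A nontrivial finite Galois difference field extension therefore kills a finite, nonzero, $\sigma$-stable subgroup of $E/\wp(E)$. Under the hypothesis of (2) there is no such extension. By Fact \ref{fact:DH}(3), the map extends to $E^\alg$ as an embedding of valued difference fields. The extension is analytic by Fact \ref{fact:CL}(2).
\end{proof}

\subsection{The Residue Field}
\begin{prop}\label{prop:res}
If $k_A\neq k_K$, then $f$ extends to a larger base.
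\end{prop}

\begin{proof}
Let $\alpha\in k_K\setminus k_A$. If the $\alpha_j$ are algebraically independent over $k_A$, choose any lifts $z$ of $\alpha$ and $z'$ of $f_k(\alpha)$. In this case put $w=(z_j)_{j\in\Z}$.

Otherwise let $m\geq1$ be least such that $\alpha_0,\dots,\alpha_m$ are dependent. Write their irreducible relation as
\[
\bar P(x_0^{p^a},x_1,\dots,x_{m-1},x_m^{p^c})=0
\]
with $a$ and $c$ maximal, or zero if $p=1$. The first and last partial derivatives of $\bar P$ do not vanish at this point. Lift $\bar P$ to $P$ over $\OO_A$. Hensel lifting for the twist $\sigma/p^a$ gives a solution $z$ with residue $\alpha$. Likewise $f(P)$ has a solution $z'$ with residue $f_k(\alpha)$. Put $w=(z_0,\dots,z_{m-1})$. Both $z_m$ and $z_{-1}$ are unramified over $A\an w^\perf$.

In either case $w$ is a Gauss tuple. Let $E$ be the maximal unramified extension of $A\an w^\perf$ in $K$, so that $\sigma E=E$. By Lemma \ref{lem:gauss}, there is a unique analytic embedding $g$ of $E$ which extends $f$, induces $f_k$, and sends $w$ to the corresponding tuple of $z'$. In the dependent case it sends $z_m$ to $z'_m$, by uniqueness of simple roots. The maps $g\sigma$ and $\sigma g$ agree on $A$, on $w$ and on the residue field, so they are equal.

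Suppose that $a\in E$ is evasive. After taking a $p$-power, it lies in a finite unramified extension $E_1$ of $A\an u$, for a finite subtuple $u$ of $w$. We claim that every bound for $a$ in $E$ has a multiple which is a bound in $E_1$.

Indeed, some multiple is a bound in a finite unramified Galois extension of $E_1\an{u'}$, where $u'$ consists of further coordinates of $w$. Lemma \ref{lem:trace} with $\delta=0$ makes it a bound in $E_1\an{u'}$. By finite satisfiability of the Gauss type, $u'$ can be replaced by a tuple from $A$. This proves the claim.

So $a$ is evasive in $E_1$, contrary to Proposition \ref{prop:gauss}. Now apply Lemma \ref{lem:criterion}.
\end{proof}

\subsection{The Value Group}
\begin{prop}\label{prop:val}
If $\Gamma_A\neq\Gamma_K$, then $f$ extends to a larger base.
\end{prop}

\begin{proof}
By taking successive roots, choose a $\Z[\sigma]$-linear map $s\colon\Qs\to K^\times$ with $vs(1)\notin\Gamma_A$. Choose $s'\colon\Qs\to K'^\times$ in the same way, with $vs'(1)=f_\Gamma(vs(1))$.

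Let $E$ be the perfect hull of $A\an{s(\Qs)}$. It is the directed union of the perfect hulls of the fields
\[
E_z=A\an{z_j:j\in\Z},\qquad z=s(1/\nu),\quad 0\neq\nu\in\Z[\sigma].
\]
By Lemma \ref{lem:mono}, the assignment $s\mapsto s'$ extends $f$ to $E$. Moreover $k_E=k_A$ and $\Gamma_E=\Gamma_A\oplus\Qs\,vs(1)$. It remains to show that a periodic class is zero.

Choose $z$ so that the class is represented, and is periodic, in $E_z$. Shifting in both directions gives
\[
a(z_j:j\geq0)-a'(z_j:j<0)=\wp\bigl(y(z_j:j\in\Z)\bigr),
\]
where $a,a',y$ are terms over $A$, and both $a$ and $a'$ represent the class. By Lemma \ref{lem:mono}, this identity follows from finitely many inequalities $\sum k_jv(z_j)>\beta$ with $\beta\in\Gamma_A$. Put $\gamma=vz$. Each inequality reads $\nu\gamma>\beta$, where $\nu=\sum k_j\sigma^j\neq0$. Split $\nu=\nu_-+\nu_+$ according to $j<0$ and $j\geq0$, and note that $|\nu_-|\leq|\nu|$.

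\textbf{Case 1.} Between $\gamma$ and any element of $\Gamma_A$ there is another element of $\Gamma_A$. Choose $\gamma'\in\Gamma_A$ strictly closer to $\gamma$ than all the thresholds $\beta/\nu$. For $j<0$, replace $z_j$ by an element of $A$ of value $\sigma^j\gamma'$. The left side of each inequality changes by
\[
|\nu_-||\gamma-\gamma'|<\nu\gamma-\beta .
\]
So the identity survives, and $a$ is equivalent to a constant.

If we are not in Case 1, we can replace $z$ by $(z/d)^{\pm1}$, with $d\in A$, so that $\gamma$ is positive and smaller than every positive element of $\Gamma_A$. Each inequality then has $\beta<0$, or else $\beta=0$ and $\nu>0$.

\textbf{Case 2.} $\Gamma_A\neq0$. For $j\geq0$, replace $z_j$ by an element of $A$ of value $\sigma^j\delta$, where $\delta>0$ is small. The inequalities survive, so $a'$ is equivalent to a constant.

\textbf{Case 3.} $\Gamma_A=0$. Here we take $d=1$. For $j<0$, replace $z_j$ by the root $z_0^{n^j}$ supplied by $s$, where $n$ is a large integer. The inequalities survive. So the class is represented in $A\an t$, for some $t\in s(\Qs)$ of positive value. This field is discretely valued with uniformizer $t$. If the class is nonzero, it therefore contains a nonzero finite sum
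\[
a_0=\sum d_it^{-i},\qquad d_i\in A,\quad i>0,\quad p\nmid i .
\]
Choose a new generator $u$ such that $a_0$ is periodic in $E_u$, say of period $l$, and $t=u^{p^e\mu}$ with $\mu\in\Z[\sigma]$ not divisible by $p$. Replace $a_0$ by its $p^e$-th root. Then $\sigma^la_0-a_0$ has negative value, and this value is not divisible by $p$ in $\Gamma_{E_u}=\Z[\sigma^{\pm1}]\,vu$. So it does not lie in $\wp(E_u)$, a contradiction.
\end{proof}

\subsection{Immediate Extensions}
From now on $K$ is immediate over $A$. Fix $b\in K\setminus A$, and put
\[
C=\{v(b-a):a\in A\}.
\]
This is an initial segment of $\Gamma_A$ with no maximum. For $r\in C$, the disc $D_r=\{x:v(x-b)>r\}$ is defined over $A$. We say that $(b_i,\dots,b_j)$ is \emph{transcendental} if the chain of polydiscs $\sigma^iD_r\times\dots\times\sigma^jD_r$ is. This depends only on $j-i$, and it holds when $i=j$.

\begin{prop}\label{prop:generic}
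If all these tuples are transcendental, then $f$ extends to a larger base.
\end{prop}

\begin{proof}
Choose $b'\in K'$ lying in all the discs $f(D_r)$. By Lemma \ref{lem:chain}, the assignment $b\mapsto b'$ extends $f$ to $E=A\an{b_j:j\in\Z}^\perf$.

A periodic class gives an identity $a(b_j:j\geq0)-a'(b_j:j<0)=\wp(y)$. It holds on a whole $A$-polydisc. Replacing the $b_j$ with $j<0$ by points of $A$ shows that the class is zero.
\end{proof}

So we may let $m\geq1$ be least such that $(b_0,\dots,b_m)$ is not transcendental. The second part of the next lemma is the analytic form of the rationality of cuts in \cite{DH}.

\begin{lem}\label{lem:cut}
\begin{enumerate}
\item Some element of $A\an{b_0,\dots,b_{m-1}}^\alg$ lies in every $\sigma^mD_r$. Some element of $A\an{b_1,\dots,b_m}^\alg$ lies in every $D_r$.
\item After multiplying $b$ by an element of $A^\times$, we have $C=\Delta^+$ or $C=\Delta^-$, for a convex subgroup $\Delta$ with $\sigma\Delta=\Delta$.
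\end{enumerate}
\end{lem}

\begin{proof}
Put $w=(b_0,\dots,b_{m-1})$. If the first assertion of (1) fails, then the chain $(\sigma^mD_r)$ is transcendental over $A\an w^\alg$. So the fibre over $w$ of any $A$-definable set contains, or misses, some $\sigma^mD_r$. The same then holds for the fibres over a whole polydisc of the chain of $w$. This contradicts the choice of $m$. The second assertion is symmetric.

For (2), let $y$ be the element given by the first assertion. It is a root of a monic polynomial $P(w,Y)$ whose coefficients are terms over $A$. For $r\in C$ define
\[
\phi(r)=\inf\Bigl\{\max_{P(x,y')=0}v(y-y') \;:\; x\in D_r\times\dots\times\sigma^{m-1}D_r\Bigr\}.
\]
Taking $x$ in $A$ shows that $\phi(r)$ is at most an element of $\sigma^mC$. Conversely, fix $s\in C$. The condition that $P(x,Y)$ has a root in $\sigma^mD_s$ is $A$-definable and true of $w$. Hence $\phi(r)\geq\sigma^ms$ for all large $r\in C$.

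The function $\phi$ is $\Tan$-definable in $(r,\sigma r,\dots,\sigma^{m-1}r)$ over the model $A\an w^\alg$. By Corollary \ref{cor:gamma}(3), on a cofinal subset of $C$ it equals $c+\nu r$. Here $c\in\Gamma_A$, and $\nu\in\Q[\sigma]$ has degree less than $m$. It follows that $\nu>0$ and $c+\nu C=\sigma^mC$.

Dividing $b$ by an element of value $c/(\sigma^m-\nu)$, we may assume that $c=0$. Then $\tau C=C$ for $\tau=\sigma^m/\nu$, and $\tau^2>\sigma$. If $C$ has a positive element, its positive part is closed under $\sigma$, and $C=\Delta^+$. Otherwise $C$ consists of negative elements and is closed under $\sigma^{-1}$, and $C=\Delta^-$.
\end{proof}

Now $\sigma C=C$, so we may use the same radius in every coordinate. Thus any $m$ consecutive $b_j$ form a $C$-chart in the sense of Section \ref{ss:cuts}. The same holds for the conjugates of any element lying in all the $D_r$.

\subsection{The Henselian Case}
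\begin{prop}\label{prop:hensel}
If $C=\Delta^+$, then $f$ extends to a larger base.
\end{prop}

\begin{proof}
We use the following observation twice. If $v_B(h)\in\Delta$ on a polydisc with radii in $\Delta$, then the same holds on every smaller polydisc with radii in $\Delta$. So if $h$ is defined over $A$, its value at a $C$-chart lies in $\Delta$.

\textbf{Step 1.} We find an approximate equation for $b$. After a translation, $b\in\MM$. Let $E_1=A\an{b_1,\dots,b_m}$, and take $y\in E_1^\alg$ lying in every $D_r$. Pass to the residue fields of the coarsening by $\Delta$. The residue of $y$ is algebraic over the Henselian residue field of $E_1$, and is a limit of its elements. So it has no other conjugate. Hence
\[
v\bigl(b^{p^a}-g(b_1,\dots,b_m)\bigr)>\Delta
\]
for some $a$ and some $g$, analytic over $A$, with $v_{B_{r_0}}(g)\geq0$ and $0\leq r_0\in\Delta$.

Choose $\lambda\in A$ with $r_0<v\lambda\in\Delta$, and $d\in A$ with $v(b-d)>v\lambda$. Replace $b$ by $(b-d)/\lambda$, and divide the relation by $\lambda^{p^a}$. Since $\sigma v\lambda-r_0>p^av\lambda$, it becomes
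\[
v\bigl(b^{p^a}-G(b_1,\dots,b_m)\bigr)>\Delta,
\]
where $b\in\MM$ and $G$ is analytic on $\MM^m$ with all coefficients in $\MM$.

\textbf{Step 2.} We adjust the last variable. Some term of $G$ involving $x_m$ has a coefficient with value in $\Delta$. Otherwise the function $x_0^{p^a}-G(x_1,\dots,x_{m-1},0)$ would contradict the observation.

Let $p^c$ be the largest power of $p$ dividing the $x_m$-exponents of all such terms, with $c=0$ if $p=1$. Delete the terms of $G$ whose $x_m$-exponent is not divisible by $p^c$. Their coefficients have values above $\Delta$, so the approximate equation is preserved. We now have
\[
G=H(x_1,\dots,x_{m-1},x_m^{p^c})
\]
with $H$ analytic. Its last partial derivative $\partial H$ has a coefficient with value in $\Delta$.

\textbf{Step 3.} We solve the equation. By the axioms there is $z\in\MM_K$ with $z^{p^a}=G(z_1,\dots,z_m)$. For $x\in\MM$ distinct from $z$, contraction gives
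\[
v\bigl(x^{p^a}-G(x^\sigma,\dots,x^{\sigma^m})\bigr)=p^av(x-z).
\]
So $z$ lies in every $D_r$. Choose a solution $z'\in\MM_{K'}$ of the transported equation. Applying the same formula to approximants from $A$ shows that $z'$ lies in every $f(D_r)$.

Put $E=A\an{z_1,\dots,z_m}^\perf$. By the observation, $\partial H$ has a value $\delta\in\Delta$ at our point. Consider the function
\[
t\longmapsto H(z_1,\dots,z_{m-1},t)-z_0^{p^a}
\]
on an $A$-disc around its zero $z_m^{p^c}$, of radius greater than $\delta$. Its linear term dominates. By Lemma \ref{lem:disc}(5), the zero lies in $A\an{z_0,\dots,z_{m-1}}$. Since also $z_0\in E$, we have $\sigma E=E$.

By Lemma \ref{lem:chain}, the assignment $z_j\mapsto z'_j$ for $1\leq j\leq m$ defines an analytic embedding of $E$. It sends $z_0$ to $z'_0$, so it commutes with $\sigma$. By Proposition \ref{prop:chain}, the field $E$ has no evasive element. Apply Lemma \ref{lem:criterion}.
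\end{proof}

\subsection{The Wild Case}\label{ss:wild}
Assume now that $C=\Delta^-$. Periodic classes can occur in this case, and we will adjoin roots for all of them. Write $\mathbf b=(b_0,\dots,b_m)$.

\begin{lem}\label{lem:additive}
Some $z\in K$ lying in every $D_r$ satisfies an equation $\sum_{j=0}^mL_j(z_j)=d$ over $A$. Here the $L_j$ are additive polynomials whose nonzero coefficients have values in $\Delta$, and $L_0,L_m\neq0$.
\end{lem}

\begin{proof}
Let $B_r$ be centred at $\mathbf b$. Let $h\neq0$ be analytic over $A$ on $B_{r_0}$, with a zero in every $B_r$. Suppose that the index $\alpha$ attains $v_{B_{r_0}}(h)$ at the centre $\mathbf b$. Then
\[
v_{B_r}(h)\leq v_{B_{r_0}}(h)+|\alpha||r_0|\qquad\text{for all }r_0\leq r\in C .
\]
Take a Taylor polynomial of $h$ of degree greater than $2|\alpha|$, centred at a point of $B_{r_0/2}$ in $A$. By Lemma \ref{lem:disc}(2) and (3), it also has a zero in every $B_r$.

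Let $P\neq0$ be a polynomial over $A$ of least total degree with this property. On some $B_s$, each $D_\alpha P$ with $\alpha\neq0$ is zero or zero-free, and so has constant value. Scale $P$ so that the least of these values is $0$.

If $x^\alpha$ is not additive, there is $0<\beta<\alpha$ with $\binom\alpha\beta\neq0$ in $A$. Since $D_\beta P$ is zero or zero-free on $B_s$, we get $vD_\alpha P\geq|s|>\Delta$. So the nonconstant Taylor terms with coefficient value in $\Delta$ are additive. Choose $r\in C$ so large that the other nonconstant terms have positive value on $B_r$. Expanding at a point of $B_r$ in $A$ gives
\[
P\equiv L-d\pmod\MM\quad\text{on }B_r,\qquad L=\sum L_j(x_j).
\]

For all large $r\in C$ we have $vP(\mathbf b)>v_{B_r}(P)\geq r\deg P$. Hence $v(L(\mathbf b)-d)>C$, whereas $v_{B_r}(L-d)\in C$ for every $r\in C$. Since $m$ consecutive $b_j$ form a $C$-chart, neither $L_0$ nor $L_m$ vanishes.

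Finally, solve $\sum L_j(\eta_j)=d-L(\mathbf b)$ for $\eta\in K$. If $v\eta\in C$, the monomial of highest degree would dominate and the left side would have value in $C$. So $v\eta>C$, and we take $z=b+\eta$.
\end{proof}

Call $u\in K$ \emph{tight} if for every $r\in C$ there is $c\in A$ with $v(u-c)>r$. Tight elements are closed under addition, $\sigma^{\pm1}$, $p$-th powers and roots, and Artin--Schreier roots. They are also closed under multiplication by elements of $A$ with value above $C$.

For a $C$-chart $w$, let $F(w)$ be the perfect hull of the Henselization of $A(w)$. Put $E(w)=A\an w^\perf$.

\begin{lem}\label{lem:move}
Assume $p>1$. Let $w$ be a $C$-chart, let $u\in F(w)$ be tight, and let $\wp(y)=u$. Then $F(w)(y)=F(w')$ for a $C$-chart $w'$. If $\epsilon$ bounds $a\in E(w)$ in $E(w')$, then $\epsilon+\delta$ bounds $a$ in $E(w)$ for every $\delta>\Delta$.
\end{lem}

\begin{proof}
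After taking a $p$-power, $u$ lies in the Henselization of $A(w)$. So $u=h(w)$, with $h$ analytic on some $B_{r_0}$. Given $r\in C$, there are $c\in A$ and $s\in C$ with $v_{B_s}(h-c)\geq r$. Since $s<0$, this gives $vD_\alpha h(w)>r$ for $\alpha\neq0$. As $r$ is arbitrary, we obtain
\[
v_{B_{r_0}}\bigl(h-h(w)\bigr)\geq nr_0\quad\text{for some }n\in\mathbf N .
\]
By Lemma \ref{lem:disc}(2), the element $u$ agrees modulo $\MM$ with a polynomial in $w$ over $A$. Every $\epsilon>\Delta$ bounds a tight element. So by Lemma \ref{lem:poly} we may assume that $u=\ell(w)$.

If all coefficients of $\ell$ have values above $\Delta$, then $u\in A+\MM$ and $y\in F(w)$. Otherwise we may assume that the first coefficient has value in $\Delta$. Let $w'$ be obtained from $w$ by replacing its first coordinate with $y$. Then $w=\pi(w')$ for an additive polynomial map $\pi$, and $F(w)(y)=F(w')$. The polydiscs $B'_r$ around $w'$ satisfy
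\[
B'_{r/(p+1)}\subseteq\pi^{-1}(B_r)\subseteq B'_{2r}\qquad(r\in C).
\]

We check that they form a transcendental chain. Let $Z$ be the zero set of a nonzero function $h'$, analytic over $A$ on one of them. The set $\pi(Z)$ contains or misses some $B_r$. If it contained one, the product of the translates of $h'$ under $y\mapsto y+j$, for $j\in\mathbf F_p$, would vanish on a polydisc. This is impossible. So $Z$ misses some $B'_r$, and $w'$ is a $C$-chart.

Finally, $E(w')=E(w)(y)$. If this extension is proper, then $-(y-c)^{p-1}$ has trace $1$ for every $c\in A$. Since $y$ is tight, Lemma \ref{lem:trace} gives the last assertion.
\end{proof}

\begin{prop}\label{prop:wild}
If $C=\Delta^-$, then $f$ extends to a larger base.
\end{prop}

\begin{proof}
Take $z$ from Lemma \ref{lem:additive}, and put $w=(z_0,\dots,z_{m-1})$. Let $F$ be the closure of $F(w)$ under adjoining Artin--Schreier roots of tight elements; if $p=1$, let $F=F(w)$. By Lemma \ref{lem:move}, $F$ is a directed union of fields $F(w')$ with $w'$ a $C$-chart. Starting from any one of them, any finite subset of $F$ is reached in finitely many steps of that lemma. Let $E$ be the union of the corresponding fields $E(w')$.

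\textbf{Step 1.} We show that $\sigma F=F$, and hence $\sigma E=E$. The nonzero roots of $L_m$ have values in $\Delta$. So, up to a constant factor and a power of Frobenius, $L_m$ is a composite of maps $x\mapsto\wp(x/u)$ with $u\in A$ and $vu\in\Delta$. The successive images of $z_m$ under these maps are tight, and the last one lies in $F(w)$. Hence $z_m\in F$. Using $L_0$ in the same way, $z_{-1}\in F$. The closure operation defining $F$ commutes with $\sigma$, so $\sigma^{\pm1}F\subseteq F$.

\textbf{Step 2.} We extend $f$ to $E$. By Fact \ref{fact:DH}(2) and saturation, $f$ extends to an embedding $g\colon F\to K'$ of valued difference fields. For each of our charts $w'$, the tuple $g(w')$ lies in the transported chain of polydiscs. By Lemma \ref{lem:chain}, there is a unique analytic embedding of $E(w')$ that extends $f$ and sends $w'$ to $g(w')$.

This embedding agrees with $g$ on $F(w')$, by the universal property of the Henselization. So the embeddings for different charts are compatible. Their union commutes with $\sigma$, because $F$ generates $E$ as a perfect analytic field.

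\textbf{Step 3.} We show that $E$ has no evasive element. Suppose that $a\in E(w')$ is evasive in $E$. By \eqref{eq:small}, all its bounds lie above $\Delta$. If $\epsilon$ is a bound in $E$, then finitely many applications of Lemma \ref{lem:move} show that $2\epsilon$ is a bound in $E(w')$. So $a$ is evasive in $E(w')$.

By Proposition \ref{prop:chain}, we have $a\equiv\ell(w')$. This is a tight element of $F$, so its class in $E$ is zero, a contradiction. Apply Lemma \ref{lem:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
The union of a chain of bases is a base, so we may assume that $f$ extends to no larger base. By Propositions \ref{prop:res} and \ref{prop:val}, the field $K$ is immediate over $A$. By Lemma \ref{lem:cut} and Propositions \ref{prop:generic}, \ref{prop:hensel} and \ref{prop:wild}, it equals $A$.
\end{proof}

\section{Model Completeness and the Frobenius Action}

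We now deduce the results stated in the introduction. From here on, definability refers to the full language, including $\sigma$.

\subsection{Model Completeness}
\begin{thm}\label{thm:mc}
The theory $\TA$ is model complete, and it is complete over every base. In particular, a completion is determined by the algebraic closure of the prime field, as a difference field.

The sorts $k$ and $\Gamma$ are stably embedded and orthogonal. Their induced structures are those of a difference field and of an ordered $\Qs$-vector space.
\end{thm}

\begin{proof}
In Theorem \ref{thm:embed}, suitable maps $f_k$ and $f_\Gamma$ always exist. Indeed, $\ACFA$ is complete over an algebraically closed inversive difference field \cite{CH}, and nonzero ordered vector spaces eliminate quantifiers.

A submodel is a base. So whenever $K_0\subseteq K$ are models, $K$ embeds over $K_0$ in an elementary extension of $K_0$. This is Robinson's test for model completeness. It follows that the embedding produced by Theorem \ref{thm:embed} is elementary, and this gives completeness over a base. The algebraic closure of the prime field is a trivially valued base, on which the analytic functions reduce to polynomials.

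Let $A$ be a base, and let $\alpha$ and $\gamma$ be tuples from $k$ and $\Gamma$. In Theorem \ref{thm:embed}, the maps $f_k$ and $f_\Gamma$ can be prescribed independently. So the type of $(\alpha,\gamma)$ over $A$ is determined by the difference field type of $\alpha$ over $k_A$, together with the ordered vector space type of $\gamma$ over $\Gamma_A$. The same holds without parameters, since an isomorphism between the algebraic closures of the prime fields in $k$ lifts uniquely. The remaining assertions follow by compactness.
\end{proof}

\subsection{The Asymptotic Theory}
\begin{thm}\label{thm:frob}
The theory $\TA$ is the asymptotic theory of the Frobenius analytic fields.
\end{thm}

\begin{proof}
In characteristic $p$, Frobenius commutes with every series with integer coefficients. For $e\in\MM$, the function
\[
u\longmapsto u^n-eF(c,c',u^q,\dots,u^{q^m})
\]
is analytic on $\MM$. It has a unit coefficient, and its constant term lies in $\MM$. So it has a zero, by Lemma \ref{lem:disc}(3). Together with Fact \ref{fact:DH}(1), this shows that any ultraproduct of structures $K_q$ with $q\to\infty$ is a model of $\TA$.

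Conversely, let $K\models\TA$. By Fact \ref{fact:DH}(1), some such ultraproduct is elementarily equivalent to $K$ as a difference field. The algebraic closures of their prime fields are then isomorphic difference fields. By Theorem \ref{thm:mc}, the two structures are elementarily equivalent in the full language.
\end{proof}

\subsection{Counting Points}
For formulas in the pure language of difference fields, the statement of Theorem \ref{intro:LW} is a theorem of Ryten and Toma\v si\'c \cite{RT}, based on \cite{H}. We reduce to that case.

\begin{cor}\label{cor:LW}
Theorem \ref{intro:LW} holds.
\end{cor}

\begin{proof}
For $X\subseteq K^n$, let
\[
D(X)=\Bigl\{\min_iv(x_i-x'_i):x\neq x'\text{ in }X\Bigr\}\subseteq\Gamma .
\]
By Theorem \ref{thm:mc} and compactness, there is $N$ such that for every member $X$ of our family, $D(X)$ has at most $N$ elements or contains an interval. By Theorem \ref{thm:frob}, the same holds in $K_q$ for large $q$. In the second case $X$ is infinite. We may therefore assume that $|D(X)|\leq N$, and argue by induction on $N$ for all families at once.

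If $N=0$, then $X$ has at most one point. Otherwise, when $D(X)$ is nonempty, choose $a\in X$ and $\lambda$ with $v\lambda=\min D(X)$. Consider the map
\[
X\to k^n,\qquad x\mapsto\operatorname{res}\bigl((x-a)/\lambda\bigr).
\]
Its fibres have fewer distances than $X$. By induction, its image is partitioned into boundedly many definable sets. Over each of them, the fibres are either all infinite or all obey the estimate with one pair $(d,\mu)$.

By Theorems \ref{thm:mc} and \ref{thm:frob}, for large $q$ these subsets of $k^n$ belong to finitely many families defined in the language of difference fields. So each is either infinite or obeys the estimate with one of finitely many pairs $(d',\mu')$, and the cases are definable. Multiplying the estimates and summing over the partition gives the required estimate for $X$.

The resulting case is definable in $b$, $a$ and $\lambda$. For large $q$ it is determined by $|X|$, so it is definable in $b$ alone.
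\end{proof}

\end{document}
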